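\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\medskip}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\cO{{\cal O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On uniformly convex norms and proper actions of Gromov monsters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We construct a finitely generated group whose Cayley graph contains an expander isometrically, and which acts properly by affine isometries on a uniformly convex Banach space. The action can also be realized on a space that satisfies the parallelogram law up to a factor arbitrarily close to $1$. It follows that a group can embed coarsely into a uniformly convex space without embedding into a Hilbert space, and that the Higson--Kasparov theorem does not extend to uniformly convex spaces.

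The hypergraph norms of Hatami are closer to the $L_p$ norms. We prove his conjecture on the Hanner inequality, and we show that our group does not embed coarsely into the spaces defined by the Gowers norms.
\end{abstract}

\noindent{\sc Keywords:} uniform convexity, proper affine actions, graphical small cancellation, Gowers norms, Hanner inequality.

\section{Introduction}

Take two vectors $x,y$ in a Banach space $X$, and consider the inequality
\begin{equation}\label{eq:J}
\|x+y\|^2+\|x-y\|^2\le J\left(\|x\|^2+\|y\|^2\right).
\end{equation}
Let $J(X)$ be the least $J$ for which it holds for all $x,y$. Always $J(X)\le 4$, and $J(X)=2$ characterizes Hilbert spaces. For $1\le p\le2$ we have $J(L_p)=2^{2/p}$ \cite{Clarkson}. If $J(X)<4$, then $X$ is uniformly non-square, and so it has an equivalent uniformly convex norm \cite{James,Enflo}.

Hatami \cite{Hatami} proved that the finer two-point inequalities of Clarkson and Hanner extend from $L_p$ to many norms defined by hypergraphs, among them the Gowers norms. This raises a general question: how much of the geometry of the $L_p$ spaces is a consequence of such inequalities? We study it for the large scale geometry of groups.

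A finitely generated group that contains an expander is often called a \emph{Gromov monster}. Such groups exist \cite{Gromov,Osajda}. They do not embed coarsely into any $L_p$ with $p<\infty$ \cite{Matousek}, and so they have no proper action on these spaces. Our main result shows that uniform convexity does not account for this, even when (\ref{eq:J}) is almost the parallelogram law.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there are a finitely generated group $\Gamma$ and a real Banach space $X$ with $J(X)\le2+\eta$ such that
\begin{itemize}
\item a Cayley graph of $\Gamma$ contains isometric copies of all the graphs of a $4$-regular expander whose girth tends to infinity;
\item $\Gamma$ acts properly on $X$ by affine isometries.
\end{itemize}
\end{theorem}

The statement is false for $\eta=0$. The group that we construct depends on $\eta$, and is given by an infinite presentation.

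\begin{corollary}\label{cor:main}
There is a finitely generated group $\Gamma$ that acts properly by affine isometries on a uniformly convex and uniformly smooth Banach space, and hence embeds coarsely into it, although
\begin{enumerate}
\item[(a)] $\Gamma$ does not embed coarsely into a Hilbert space, or into any $L_p$ with $1\le p<\infty$;
\item[(b)] $\Gamma$ does not satisfy the Baum--Connes conjecture with coefficients.
\end{enumerate}
\end{corollary}

In Section~\ref{sec:hyper} we return to the hypergraph norms, for which the analogy with $L_p$ goes further. Theorem~\ref{thm:Hanner} proves Conjecture~3.15 of \cite{Hatami}. Theorem~\ref{thm:Gowers} shows that in Corollary~\ref{cor:main}~(a) one can replace $L_p$ by the space defined by any Gowers norm.

\subsection{Notations and Definitions}

For a graph $G$, we denote by $E(G)$ the set of \emph{oriented} edges. Thus every $e\in E(G)$ has a tail, a head, and a reverse $\bar e$. A path is \emph{reduced} if no edge in it is followed by its reverse. The graph distance is $d$. For a function $v$ on $E(G)$, we write $|v|_p$ for its $\ell_p$ norm, and for a path $\gamma$ we put
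$$\int_\gamma v:=\sum_{e\in\gamma}\bigl(v(e)-v(\bar e)\bigr).$$
The indicator function of $e$ is $1_e$. The \emph{non-backtracking operator} is given by $(Bv)(e)=\sum v(e')$, where the sum is over all $e'\ne\bar e$ whose head is the tail of $e$.

An \emph{expander} is a sequence of finite connected regular graphs of a fixed degree, with sizes tending to infinity, for which there is a constant $C$ such that every Hilbert space valued function $F$ on the vertices of one of the graphs satisfies
\begin{equation}\label{eq:poincare}
\E_u\|F(u)-\E F\|^2\le C\,\E_{u\sim v}\|F(u)-F(v)\|^2.
\end{equation}
A \emph{coarse embedding} of a graph, or of a sequence of graphs, consists of uniformly Lipschitz maps $f$ such that $\|f(u)-f(v)\|\to\infty$ uniformly as $d(u,v)\to\infty$. An affine isometric action of a finitely generated group is \emph{proper} if $\|g\cdot0\|\to\infty$ as the word length of $g$ tends to infinity. In that case $g\mapsto g\cdot0$ is a coarse embedding.

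\subsection{Proper actions and uniform convexity}

Higson and Kasparov \cite{HK} proved the Baum--Connes conjecture with coefficients for groups that act properly on a Hilbert space. Kasparov and Yu \cite{KY} proved the coarse Novikov conjecture for bounded geometry spaces that embed coarsely into a uniformly convex space. It is therefore natural to ask whether, for groups, the latter hypothesis is weaker than embeddability into a Hilbert space, and whether the Higson--Kasparov theorem holds for uniformly convex spaces. Corollary~\ref{cor:main} answers both questions. To our knowledge they were open.

The closest earlier results are the following. Every countable group acts properly on a reflexive space \cite{BG,HP}. Hyperbolic groups act properly on $\ell_p$ for large $p$ \cite{Yu}, and there are versions of this for relatively hyperbolic groups \cite{CD}. Osajda \cite{Osajda}, building on his work with Arzhantseva \cite{AO}, constructed non-exact groups that act properly on a Hilbert space; such groups cannot contain expanders. In the opposite direction, Naor and Silberman \cite{NS} showed that Gromov's random groups have a fixed point in every isometric action on a uniformly convex Banach lattice.

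An orbit map in Theorem~\ref{thm:main} restricts to a coarse embedding of an expander; for the question of whether such embeddings exist see \cite{Pisier,MN,Braga}. The theorem requires considerably more, since the embedding has to extend to the whole group and be equivariant. Every edge of the Cayley graph may lie in infinitely many translates of the expander graphs, so embeddings of these translates cannot simply be added together.

Our proof has two parts. In Section~\ref{sec:girth} we show that a function on the edges of a graph of large girth can be made into a gradient by a correction that acts only at long range, and that is very small with respect to a suitable norm. In Section~\ref{sec:action} we apply these corrections successively in all the relators of the group. This produces one norm for every choice of a base vertex, and the key point (Lemma~\ref{lem:root}) is that all these norms are almost equal.

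Several ideas come from elsewhere. The comparison of norms attached to different roots of a tree goes back to Pytlik and Szwarc \cite{PS}. The operator in Lemma~\ref{lem:T} is of the kind studied by Dungey \cite{Dungey}. The tree-like structure of small subsets of a graph of large girth is exploited in \cite{CMM}. The use of nontrivial type to convexify an almost convex function is in the spirit of Kalton \cite{Kalton}, and we carry it out with Maurey's sampling argument. Covers of labelled graphs are used as relators in \cite{AO,Osajda}. Finally, Lemma~\ref{lem:deep}~(a) is a form of the Behrstock inequality; see \cite{BBF}.

\section{Norms on Graphs of Large Girth}\label{sec:girth}

Throughout this section $1<p<2$, $\frac1p+\frac1{p'}=1$, and $0<\kappa\le\frac1{100}$. Our goal is the following theorem.

\begin{theorem}\label{thm:local}
For every $\epsilon>0$ and every integer $r\ge1$, there are integers $R\ge r$ and $g$, and reals $\lambda_r,\ldots,\lambda_R$ with sum $1$, such that the following holds. Let $\Theta$ be a finite $4$-regular graph of girth at least $g$, and let
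\begin{equation}\label{eq:K}
K:=-\sum_{n=r}^R\lambda_nB^n .
\end{equation}
Then there is a norm $N$ on $\R^{E(\Theta)}$, invariant under the automorphisms of $\Theta$, such that
\begin{enumerate}
\item[(a)] $N$ satisfies (\ref{eq:J}) with $J=2^{2/p}(1+10\kappa)^4$;
\item[(b)] $N(1_e)\le2$ for every $e$;
\item[(c)] $|Kv|_\infty\le\epsilon N(v)$ for every $v$.
\end{enumerate}
\end{theorem}

The next observation explains the role of $K$.

\begin{observation}\label{obs:exact}
If the girth of $\Theta$ exceeds $2R+4$, then $\int_\gamma(v+Kv)=0$ for every $v$ and every closed path $\gamma$ in $\Theta$.
\end{observation}
\begin{proof}
We may assume $v=1_e$. For every reduced path $e=e_0,\ldots,e_n$ with $0\le n\le R$, let $f$ take the value $1-\sum_{r\le i\le n}\lambda_i$ at the head of $e_n$. Let $f=0$ at all other vertices. These paths form a tree, and $f$ vanishes at its leaves. Hence the integral of $v+Kv$ over any edge is the increment of $f$ along that edge.
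\end{proof}

We prove Theorem~\ref{thm:local} in Section~\ref{sec:prooflocal}, after two lemmas.

\subsection{A nilpotent contraction}

\begin{lemma}\label{lem:T}
Let $\nu=\kappa/(2\pi)$. For every integer $R\ge2$ there are a real Euclidean space, a unit vector $\psi$ in it, and a linear contraction $T$ with $T^R=0$, with the following properties. Put $A:=I-T$ and $[x]:=(|x|^2-|Tx|^2)^{1/2}$. Then
\begin{equation}\label{eq:sector}
|\ip{Ax}{y}|\le2[x][y],\qquad |\ip{Tx}{y}-\ip{x}{Ty}|\le\kappa[x][y],
\end{equation}
and, for an absolute constant $C$,
\begin{equation}\label{eq:psi}
[\psi]^2\le CR^{-\nu},\qquad \Lambda:=\sum_{n\in\mathbb Z}|\ip{T^{|n|}\psi}{\psi}|\le CR^{\nu}.
\end{equation}
\end{lemma}
\begin{proof}
Take the real polynomials in $\zeta$ of degree less than $R$, with the inner product of $L_2$ of the unit circle with normalized measure. Let $a(\zeta)=(1-\zeta)^\nu$, and let $Ax$ be the power series of $ax$ truncated modulo $\zeta^R$. Since $a(0)=1$, we have $T^R=0$.

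On the circle $|\arg a|\le\nu\pi/2$ and $|a|\le2^\nu$. Hence
$$1-|1-a|^2=2\,{\rm Re}\,a-|a|^2\ge|a|/2 .$$
As $\ip{Ax}{y}=\int ax\bar y$ and $|Tx|^2\le\int|1-a|^2|x|^2$, we obtain
$$|x|^2-|Tx|^2\ge\frac12\int|a||x|^2 .$$
Now (\ref{eq:sector}) follows from the Cauchy--Schwarz inequality and $|a-\bar a|\le\pi\nu|a|$.

Let $\psi=R^{-1/2}(1+\zeta+\ldots+\zeta^{R-1})$, so that $|\psi(\zeta)|^2\le\min(R,4R^{-1}|1-\zeta|^{-2})$. Splitting the circle at $|1-\zeta|=1/R$ gives $\int|a|^{\pm1}|\psi|^2=O(R^{\pm\nu})$. The first bound in (\ref{eq:psi}) follows from $[\psi]^2\le2\ip{A\psi}{\psi}$. The second follows from $\ip{T^n\psi}{\psi}=\int(1-a)^n|\psi|^2$ and $1-|1-a|\ge|a|/4$.
\end{proof}

\subsection{Changing the orientation}

Fix $R$ and the objects of Lemma~\ref{lem:T}, and let $\Theta$ be a finite $4$-regular graph. For $v\in\R^{E(\Theta)}$ put
$$m_e(v):=\sum_{n=0}^{R-1}(B^nv)(e)\,T^n\psi .$$
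Since $T^R=0$, these vectors satisfy
\begin{equation}\label{eq:rec}
m_e(v)=v(e)\psi+T\sum m_{e'}(v),
\end{equation}
where the sum is over all $e'\neq\bar e$ whose head is the tail of $e$. An \emph{orientation} is a set $\cO$ that contains exactly one of $e,\bar e$ for every $e$. It defines a Hilbertian semi-norm
$$Q_\cO(v):=\Bigl(\sum_{e\in\cO}[m_e(v)]^2\Bigr)^{1/2}\le\sum_{n<R}|B^nv|_2\le3^R|v|_2 .$$

For $Z\subseteq E(\Theta)$, let $U(Z)$ be the set of vertices within distance $R$ of an endpoint of an edge of $Z$. Call $Z$ \emph{small} if the edges that meet $U(Z)$ form a forest. We say that $\cO$ \emph{fits} $Z$ if every vertex of $U(Z)$ is the tail of exactly one edge of $\cO$. In this case $\cO$ also fits every subset of $Z$.

If $Z$ is small, then the leaves of this forest lie outside $U(Z)$. Directing each of its trees towards a leaf, and the remaining edges arbitrarily, gives an orientation that fits $Z$. By choosing the leaf suitably we can make it contain any one prescribed oriented edge.

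\begin{lemma}\label{lem:orient}
Let $Z$ be small, let $\cO$ and $\cO'$ fit $Z$, and let $v$ be supported on $Z$. Then
$$Q_{\cO'}(v)\le(1+2\kappa)Q_\cO(v)+3\Lambda^{1/p'}|v|_p .$$
\end{lemma}
\begin{proof}
Both $v(e)$ and $m_e:=m_e(v)$ vanish unless the two endpoints of $e$ are in $U:=U(Z)$. At a vertex of $U$, the in-degree and the out-degree of $\cO\setminus\cO'$ are equal, and at most $1$. So the edges of $\cO\setminus\cO'$ that meet $U$ split into edge-disjoint directed paths, with inner vertices in $U$ and ends outside $U$.

Consider one such path $e_1,\ldots,e_l$. Put
$$x_i=m_{e_i},\qquad y_i=m_{\bar e_i},\qquad \alpha_i=v(e_i),\qquad \beta_i=v(\bar e_i).$$
These vanish for $i=1,l$, and we extend them by zero to all $i\in\mathbb Z$. In (\ref{eq:rec}), the edges outside the path contribute equally to $x_{i+1}$ and to $y_i$. Hence for all $i$,
$$x_{i+1}-Tx_i-\alpha_{i+1}\psi=y_i-Ty_{i+1}-\beta_i\psi .$$
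Define the finitely supported sequences
$$x''_i=\sum_{j\le i}\alpha_jT^{i-j}\psi,\qquad y''_i=\sum_{j\ge i}\beta_jT^{j-i}\psi,\qquad x'=x-x'',\qquad y'=y-y''.$$
Then $x'_{i+1}+Ty'_{i+1}=y'_i+Tx'_i$. For a sequence write $[x]^2=\sum_i[x_i]^2$. Taking squared lengths in the last identity, summing over $i$, and using (\ref{eq:sector}), we get
$$[y']^2-[x']^2=2\sum_i\bigl(\ip{x'_i}{Ty'_i}-\ip{Tx'_i}{y'_i}\bigr)\le2\kappa[x'][y'] .$$
Thus $[y']\le(1+2\kappa)[x']$.

The sum over $i$ in $[x'']^2$ telescopes. The sequence $\ip{T^{|n|}\psi}{\psi}$ is bounded by $1$, so its $\ell_{p'/2}$ norm is at most $\Lambda^{2/p'}$. By Young's inequality,
$$[x'']^2=\sum_{i,j}\alpha_i\alpha_j\ip{T^{|i-j|}\psi}{\psi}\le\Lambda^{2/p'}|\alpha|_p^2 .$$
The same holds for $y''$ and $\beta$. Therefore
$$[y]\le(1+2\kappa)[x]+\Lambda^{1/p'}(2|\alpha|_p+|\beta|_p).$$
Since $p\le2$, the sum of $|\alpha|_p^2$ over all the paths is at most $|v|_p^2$, and so is the sum of $|\beta|_p^2$. The lemma follows from the triangle inequality in $\ell_2$.
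\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:prooflocal}

Let $R>r$ be large, as specified at the end of the proof. Put $\delta=\kappa\Lambda^{-1/p'}\le1$ and
$$N_\cO(v):=\bigl(|v|_p^2+\delta^2Q_\cO(v)^2\bigr)^{1/2}.$$
This norm satisfies (\ref{eq:J}) with $J=2^{2/p}$, and $N_\cO(v)\le(1+3^R)|v|_p$. Choose $\tau>0$ and an integer $L\ge3$ with
$$3^R\tau^{1-p/2}\le\kappa,\qquad 2(1+3^R)L^{1/p-1}\le\kappa .$$
Then choose $g$ so large that in a $4$-regular graph of girth at least $g$, every set of at most $(L+1)\tau^{-p}$ edges is small.

The set $Z(v):=\{e:|v(e)|>\tau|v|_p\}$ has at most $\tau^{-p}$ elements. We say that $\cO$ fits $v$ if it fits $Z(v)$. Any $L+1$ vectors are fitted by a common orientation. The restriction of $v$ to the complement of $Z(v)$ has $\ell_2$ norm at most $\tau^{1-p/2}|v|_p$, so every $Q_\cO$ is at most $\kappa|v|_p$ on it. If $\cO$ and $\cO'$ fit $v$, then Lemma~\ref{lem:orient}, applied to the restriction of $v$ to $Z(v)$, gives
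$$\delta Q_{\cO'}(v)\le(1+2\kappa)\delta Q_\cO(v)+6\kappa|v|_p .$$
Let $F(v)$ be the maximum of $N_\cO(v)$ over the orientations that fit $v$. We have shown that
\begin{equation}\label{eq:F}
N_\cO(v)\le F(v)\le(1+8\kappa)N_\cO(v)\qquad\mbox{whenever $\cO$ fits $v$.}
\end{equation}
The function $F$ is absolutely homogeneous, invariant under automorphisms, and at least $|\cdot|_p$. So
$$N(v):=\inf\Bigl\{\sum_iF(v_i):v=\sum_iv_i\Bigr\}$$
is an invariant norm. We claim that
\begin{equation}\label{eq:NF}
N\le F\le(1+10\kappa)N .
\end{equation}
Suppose $N(v)<1$. Then $v$ is the mean of a random vector $w$ with finitely many values and $F(w)\le1$. Let $w_1,\ldots,w_L$ be independent copies of $w$, with average $\bar w$. By symmetrization, and since $\ell_p$ has type $p$ with constant $1$, we have $\E|v-\bar w|_p\le2L^{1/p-1}$. Fix an outcome for which this bound holds, and an orientation $\cO$ that fits $v,w_1,\ldots,w_L$. Then
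$$N_\cO(v)\le N_\cO(\bar w)+N_\cO(v-\bar w)\le1+\kappa .$$
Together with (\ref{eq:F}) this proves (\ref{eq:NF}).

Part (a) follows from (\ref{eq:F}) and (\ref{eq:NF}), using an orientation that fits $x$, $y$, $x+y$ and $x-y$.

For (b), take $\cO$ that fits $1_e$ and contains $\bar e$. By induction along the path, no edge of a reduced path of length at most $R$ that starts with $e$ belongs to $\cO$. Hence $Q_\cO(1_e)=0$ and $N(1_e)\le1+8\kappa$.

For (c), put $\mu_n=\ip{AT^n\psi}{\psi}$, and note that $\sum_{n\le R}\mu_n=1$ and $\mu_R=0$. Given $v$ and $e$, take $\cO$ that fits $v$ and contains $e$. By (\ref{eq:sector}),
$$\Bigl|\sum_{n\le R}\mu_n(B^nv)(e)\Bigr|=|\ip{Am_e(v)}{\psi}|\le2[\psi]\,Q_\cO(v)\le4[\psi]\,\delta^{-1}N(v).$$
By (\ref{eq:psi}) we have $[\psi]\delta^{-1}=O(\kappa^{-1}R^{\nu(1/p'-1/2)})$, which tends to $0$ as $R\to\infty$ because $p'>2$. Moreover $|\mu_n|\le2[\psi]\to0$, and $|B^nv|_\infty\le3^nN(v)$. So if $R$ is large enough in terms of $p,\kappa,\epsilon,r$, then (c) holds with $\lambda_n=\mu_n/(\mu_r+\ldots+\mu_R)$. \hfill\rule{2mm}{2mm}

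\section{Structure of the Group}\label{sec:group}

Given $\eta>0$, fix $p$ and $\kappa$ as in Section~\ref{sec:girth} so that
\begin{equation}\label{eq:eta}
2^{2/p}(1+10\kappa)^6\le2+\eta .
\end{equation}

\subsection{The presentation}

Let $G_n$ be the Cayley graph of the subgroup of $SL_2(\mathbb Z/3^n\mathbb Z)$ generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
These $4$-regular graphs form an expander by Selberg's theorem (see \cite{Lubotzky}), so their diameters are $O(n)$. Their girths are at least a constant times $n$ \cite{Margulis}. For $m\ge n$, the graph $G_m$ is a regular cover of $G_n$.

A \emph{labelling} by a set $S$ assigns to every oriented edge an element of $S\cup S^{-1}$, with inverse labels on reverse edges. Osajda's theorem \cite[Theorem~2.7]{Osajda} applies to any sequence of finite connected graphs of bounded degree, with girth tending to infinity and diameter bounded by a constant times the girth. It yields a subsequence $\Delta_1,\Delta_2,\ldots$ of $(G_n)$, with girths $c_1<c_2<\ldots$, and a labelling of all the $\Delta_k$ by one \emph{finite} set $S$, such that
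\begin{enumerate}
\item[(L1)] distinct edges with the same tail have distinct labels;
\item[(L2)] if two distinct reduced paths, in $\Delta_j$ and $\Delta_k$ (possibly $j=k$), have the same label, then their length is at most $\min(c_j,c_k)$.
\end{enumerate}
Define
\begin{equation}\label{eq:param}
M_k=|E(\Delta_k)|,\qquad s_k=4^{9c_k+2},\qquad \epsilon_k=\frac{2^{-k}\kappa}{s_k\sqrt{M_k}},\qquad r_k=20c_k .
\end{equation}
Apply Theorem~\ref{thm:local} with $\epsilon_k$ and $r_k$, and let $R_k$ be the resulting value of $R$. Let $\Theta_k$ be a graph $G_m$ that covers $\Delta_k$, and whose girth $g_k$ is large enough for that theorem and satisfies $g_k\ge100R_k$. Pull the labelling of $\Delta_k$ back to $\Theta_k$, and let
$$\Gamma:=\langle\, S\mid\mbox{the labels of all closed paths in }\Theta_1,\Theta_2,\ldots\,\rangle .$$
Let $Y$ be the Cayley graph of $\Gamma$ with respect to $S$.

By (L2), two reduced paths in $\Theta_j$ and $\Theta_k$ that have the same label and length greater than $\min(c_j,c_k)$ differ by a deck transformation; in particular $j=k$. So the pieces in $\Theta_k$ have length at most $c_k$, and the presentation satisfies the graphical small cancellation condition $Gr'(1/6)$ of \cite{Gruber}.

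We need only one fact about such presentations, namely Greendlinger's lemma. Every trivial word has a van Kampen diagram whose faces are labelled by simple cycles and whose interior arcs are pieces \cite[Lemma~2.13]{Gruber}. The classical count \cite[Section~V.4]{LS} then gives the following.
\begin{enumerate}
\item[(G)] Every reduced path of positive length in $Y$ whose two ends coincide has a subpath $\rho$ of this form: for some $j$, it is the image under a label-preserving map $\Theta_j\to Y$ of a subpath of a simple cycle $C$ of $\Theta_j$, and $|\rho|\ge|C|-3c_j$.
\end{enumerate}

Every label-preserving map $\Theta_k\to Y$ is injective. Indeed, otherwise apply (G) to the image of a shortest path $\sigma$ between two identified vertices. Since $|\rho|>c_j$, we have $j=k$, and after a deck transformation $\sigma$ contains more than half of $C$. This is impossible.

We call the image of such a map a \emph{relator of level $k$}. By the remark on deck transformations we have:
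\begin{enumerate}
\item[(R1)] two distinct relators of levels $j$ and $k$ have no common reduced path of length greater than $\min(c_j,c_k)$;
\item[(R2)] an edge of $Y$ lies in at most $M_k$ relators of level $k$.
\end{enumerate}

\subsection{Gates and deep edges}

Call a path in $Y$ \emph{taut} if it is reduced, and its length exceeds the distance between its ends by at most $2$. Subpaths of taut paths are taut.

\begin{lemma}\label{lem:gate}
Let $\Theta$ be a relator of level $k$.
\begin{enumerate}
\item[(a)] Every geodesic of $Y$ between two vertices of $\Theta$ lies in $\Theta$.
\item[(b)] Let $\alpha,\beta$ be taut paths from a vertex $o$ to distinct vertices $a,b$ of $\Theta$, using no edge of $\Theta$. Then $d(a,b)\le c_k$, and for some $j$, a relator of level $j$ contains a final segment of $\alpha$ of length at least $g_j/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with (b). Let $\sigma$ be a shortest path in $\Theta$ from $a$ to $b$. The path $\alpha\sigma\beta^{-1}$ is reduced. By (G) it has a subpath $\rho$ that runs along a simple cycle $C$ in a relator $\Theta'$ of some level $j$, with $|\rho|\ge|C|-3c_j$.

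If $\Theta'=\Theta$, then $\rho$ is a subpath of $\sigma$, contradicting the choice of $\sigma$. So by (R1), at most $\min(c_j,c_k)$ edges of $\rho$ come from $\sigma$. A taut subpath of $C$ has length at most $|C|/2+1$. Hence each of $\alpha$ and $\beta^{-1}$ contributes at least $|C|/2-4c_j-1\ge g_j/3$ edges to $\rho$. In particular $\rho$ contains $\sigma$, and (b) follows.

If (a) fails, then there is a geodesic $\alpha$ of positive length with both ends in $\Theta$ and no edge in $\Theta$. The same argument, with $\beta$ of length zero, gives a contradiction.
\end{proof}

Fix a vertex $o$ and a relator $\Theta$ of level $k$. A \emph{gate} of $\Theta$ for $o$ is the first vertex in $\Theta$ of some geodesic from $o$ to a vertex of $\Theta$. By Lemma~\ref{lem:gate}, the rest of this geodesic lies in $\Theta$, and any two gates are within distance $c_k$. The \emph{depth} of a vertex $x\in\Theta$ is
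$$h(x):=d(o,x)-d(o,\Theta).$$
A vertex of $\Theta$ nearest to $o$ is a gate, so all gates have depth at most $c_k$. Thus
\begin{equation}\label{eq:depth}
\begin{array}{c}
\mbox{every geodesic from $o$ to $x$ meets $\Theta$ in a final segment}\\
\mbox{whose length is between $h(x)-c_k$ and $h(x)$.}
\end{array}
\end{equation}

\begin{definition}
An edge of $\Theta$ is \emph{shallow} in $\Theta$ for $o$ if both of its endpoints have depth at most $4c_k$. Otherwise it is \emph{deep} in $\Theta$ for $o$. An edge of $Y$ is \emph{free} for $o$ if it is not deep in any relator.
\end{definition}

Note that every edge is free for each of its endpoints.

\begin{lemma}\label{lem:deep}
Let $o$ and $o'$ be equal or adjacent vertices of $Y$.
\begin{enumerate}
\item[(a)] Every edge is deep for $o$ in at most one relator.
\item[(b)] In a relator $\Theta$ of level $k$, the endpoints of all the edges that are shallow for $o$ or for $o'$ are within distance $9c_k$ of each other. In particular at most $s_k$ oriented edges are shallow in $\Theta$ for $o$.
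\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ be deep in relators of levels $j$ and $k$. By (\ref{eq:depth}), a geodesic from $o$ to an endpoint of $e$ has its last $3c_j$ edges in the first relator and its last $3c_k$ edges in the second. By (R1) the two relators coincide. This proves (a).

For (b), by (\ref{eq:depth}) it suffices to show that a gate for $o$ and a gate for an adjacent $o'$ are within distance $c_k$. If $oo'$ is an edge of $\Theta$, then these gates are $o$ and $o'$. Otherwise, follow the edge $oo'$ by a geodesic from $o'$ that first meets $\Theta$ at the given gate, and cancel a backtrack if there is one. This is a taut path from $o$ with no edge in $\Theta$, so Lemma~\ref{lem:gate}~(b) applies.
\end{proof}

\section{Geometry of the Action}\label{sec:action}

Every relator $\Theta$ of level $k$ carries the operator $K_\Theta$ and the norm $N_\Theta$ of Theorem~\ref{thm:local}. Both are invariant under graph automorphisms, so they are well defined and compatible with the action of $\Gamma$ on $Y$. Write $K_\Theta(e',e)=(K_\Theta1_e)(e')$. Then $|K_\Theta(e',e)|\le2\epsilon_k$.

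If this entry is nonzero, then $e$ and $e'$ are the first and last edges of a reduced path in $\Theta$ of length between $r_k+1$ and $R_k+1$. Such a path is a geodesic. So for equal or adjacent $o,o'$, Lemma~\ref{lem:deep}~(b) gives
\begin{equation}\label{eq:vanish}
K_\Theta(e',e)=0\quad\mbox{if $e$ is shallow in $\Theta$ for $o$, and $e'$ is shallow in $\Theta$ for $o'$.}
\end{equation}

\subsection{Successive corrections}

A \emph{chain} from $e_0\in E(Y)$ is a sequence $e_0,\Theta^1,e_1,\ldots,\Theta^n,e_n$ with $n\ge1$, where the $\Theta^i$ are relators, $\Theta^i\ne\Theta^{i+1}$, the edges $e_{i-1},e_i$ are in $E(\Theta^i)$, and the \emph{weight} $\prod_iK_{\Theta^i}(e_i,e_{i-1})$ is nonzero. Applying (\ref{eq:vanish}) and Lemma~\ref{lem:deep}~(a) alternately gives the following.

\begin{observation}\label{obs:chain}
If $e_0$ is free for $o$, then in every chain from $e_0$, and for every $i\ge1$, the edge $e_{i-1}$ is shallow and the edge $e_i$ is deep in $\Theta^i$ for $o$.
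\end{observation}

Take $o$ to be an endpoint of $e_0$. Then $e_i$ determines $\Theta^i$, and if this relator has level $k$, there are at most $s_k$ choices for $e_{i-1}$. Since $2\epsilon_ks_k\le\kappa$, the chains of length $n$ from $e_0$ to a given edge have total absolute weight at most $\kappa^n$.

For $z=1_{e_0}$, we can therefore define $u_\Theta(e)$ as the sum of the weights of the chains from $e_0$ that end with $\Theta,e$. We extend this definition linearly to all finitely supported $z:E(Y)\to\R$. For given $z$ and $e$, only finitely many $u_\Theta(e)$ are nonzero. Put
$$\theta_z:=z+\sum_\Theta u_\Theta,\qquad v_\Theta:=\Bigl(z+\sum_{\Theta'\ne\Theta}u_{\Theta'}\Bigr)\Big|_{E(\Theta)} .$$
Splitting off the last step of a chain shows that
\begin{equation}\label{eq:uv}
u_\Theta=K_\Theta v_\Theta .
\end{equation}
Thus $\theta_z=v_\Theta+K_\Theta v_\Theta$ on $E(\Theta)$. By Observation~\ref{obs:exact}, the integral of $\theta_z$ over a closed path in a relator is zero. Up to backtracking, every closed path in $Y$ is a product of conjugates of such paths. Hence
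\begin{equation}\label{eq:closed}
\int_\gamma\theta_z=0\qquad\mbox{for every closed path $\gamma$ in $Y$.}
\end{equation}

\subsection{An invariant norm}

For a vertex $o$, let $v^o_\Theta$ agree with $v_\Theta$ on the edges that are deep in $\Theta$ for $o$, and vanish on the shallow ones. Define
$$\|z\|_o^2:=|z|_2^2+\sum_{k\ge1}\frac{\kappa^2}{s_k}\sum_{\Theta\ {\rm of\ level}\ k}N_\Theta(v_\Theta^o)^2 .$$
For the moment this may be infinite. If $z$ is supported on edges that are free for $o$, then Observation~\ref{obs:chain} and Lemma~\ref{lem:deep}~(a) show that all the $v^o_\Theta$ vanish. Hence
\begin{equation}\label{eq:free}
\|z\|_o=|z|_2\qquad\mbox{if $z$ is supported on edges that are free for $o$.}
\end{equation}

\begin{lemma}\label{lem:root}
For every finitely supported $z$ and all vertices $o,o'$, we have
$$\|z\|_{o'}\le(1+10\kappa)\|z\|_o<\infty .$$
Moreover $|\theta_z(e)|\le2\|z\|_o$ if $o$ is an endpoint of $e$.
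\end{lemma}
\begin{proof}
First let $o$ and $o'$ be equal or adjacent. If $e$ is shallow for $o'$ in a relator $\Theta$ of level $k$, then by (\ref{eq:uv}), (\ref{eq:vanish}) and Theorem~\ref{thm:local}~(c),
\begin{equation}\label{eq:ubound}
|u_\Theta(e)|=|(K_\Theta v^o_\Theta)(e)|\le\epsilon_kN_\Theta(v^o_\Theta).
\end{equation}
Let $V_k(e)$ be the sum of the right-hand side of (\ref{eq:ubound}) over the relators of level $k$ in which $e$ is shallow for $o'$. By (R2), the Cauchy--Schwarz inequality, Lemma~\ref{lem:deep}~(b) and (\ref{eq:param}),
$$|V_k|_2^2\le\epsilon_k^2M_ks_k\sum_{\Theta\ {\rm of\ level}\ k}N_\Theta(v^o_\Theta)^2\le4^{-k}\|z\|_o^2 .$$
So $V:=|z|+\sum_kV_k$ satisfies $|V|_2\le2\|z\|_o$. If $o'=o$ is an endpoint of $e$, then $e$ is free for $o$, and $|\theta_z(e)|\le V(e)$. This proves the last assertion.

If $e$ is deep in $\Theta$ for $o'$, then by Lemma~\ref{lem:deep}~(a) it is shallow for $o'$ in all the other relators that contain it. Hence $|v_\Theta(e)|\le V(e)$, and each $e$ occurs in this way for at most one $\Theta$. Writing $D_{o'}:=(\sum_\Theta|v_\Theta^{o'}|_2^2)^{1/2}$, we conclude that
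\begin{equation}\label{eq:D}
D_{o'}\le2\|z\|_o\qquad\mbox{if $o$ and $o'$ are equal or adjacent.}
\end{equation}

Now let $o$ and $o'$ be arbitrary. The vector $v^{o'}_\Theta-v^o_\Theta$ is the restriction of $v^{o'}_\Theta$ to the edges shallow for $o$, minus the restriction of $v^o_\Theta$ to the edges shallow for $o'$. Each of these has at most $s_k$ nonzero entries. By Theorem~\ref{thm:local}~(b),
$$N_\Theta(v^{o'}_\Theta-v^o_\Theta)\le2\sqrt{s_k}\,\bigl(|v^{o'}_\Theta|_2+|v^o_\Theta|_2\bigr).$$
Therefore
\begin{equation}\label{eq:compare}
\|z\|_{o'}\le\|z\|_o+2\kappa(D_o+D_{o'}).
\end{equation}
By (\ref{eq:D}) and (\ref{eq:compare}), finiteness of $\|z\|_o$ passes from a vertex to its neighbours. Starting from (\ref{eq:free}), we see that $\|1_e\|_o$ is finite for all $e$ and $o$. By subadditivity, so is every $\|z\|_o$.

Finally, use (\ref{eq:D}) with equal vertices in (\ref{eq:compare}). This gives
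$$\|z\|_{o'}\le\|z\|_o+4\kappa(\|z\|_o+\|z\|_{o'})$$
for all $o,o'$, and $\frac{1+4\kappa}{1-4\kappa}\le1+10\kappa$.
\end{proof}

\subsection{Free edges on a geodesic}

\begin{lemma}\label{lem:proper}
Let $\gamma$ be a geodesic from $x$ to $y$, with its edges directed towards $y$.
\begin{enumerate}
\item[(a)] If $e_0\in\gamma$ is free for $y$, then $\int_\gamma\theta_{1_{e_0}}=1$.
\item[(b)] The length of $\gamma$ is bounded by a function of the number of its edges that are free for $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
All gates and depths in this proof are taken for $y$.

(a) It suffices to show that no chain $e_0,\Theta^1,\ldots,\Theta^n,e_n$ ends at an edge of $\gamma$ or at its reverse. Let $\Theta^i$ have level $k$, and let $x_i$ be the head of $e_i$. By Observation~\ref{obs:chain}, the depth of $x_i$ in $\Theta^i$ is at least $4c_k$, and at most $4c_k+R_k+1<g_k/3$.

We claim that for $1\le i<n$, the relator $\Theta^{i+1}$ has a unique gate, which lies in $\Theta^i$ within distance $c_k$ of $x_i$. Take a geodesic from $y$ to $x_i$. By (\ref{eq:depth}) its last $3c_k$ edges are in $\Theta^i$. So by (R1) it enters $\Theta^{i+1}$ at a vertex $a\in\Theta^i$ with $d(a,x_i)\le c_k$. Let $\alpha$ be its part from $y$ to $a$; the last $2c_k$ edges of $\alpha$ are in $\Theta^i$. If there were another gate, then by Lemma~\ref{lem:gate}~(b) some relator of level $j$ would contain a final segment of $\alpha$ of length at least $g_j/3$. By (R1) this relator would be $\Theta^i$, contradicting the upper bound on the depth of $x_i$. The claim follows.

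Suppose now that $e_n$ or $\bar e_n$ is on $\gamma$, and let $k$ be the level of $\Theta^1$. Applying the claim for $i=n-1,\ldots,1$, we find that $\gamma$ contains a vertex $a\in\Theta^1$ within distance $c_k$ of $x_1$.

In $\Theta^1$, the ball of radius $2R_k$ about the head of $e_0$ is an isometrically embedded tree. In this tree, $x_1$ lies on the side of the head of $e_0$, at distance at least $20c_k$ from it. So $a$ is closer to the head of $e_0$ than to its tail, and is at distance at least $19c_k$ from the head. Hence $a$ comes at least $19c_k$ steps after $e_0$ on $\gamma$. Then the head of $e_0$ has depth at least $19c_k$ in $\Theta^1$, contradicting the assumption that $e_0$ is free.

(b) Let $\gamma$ have $n$ free edges, and suppose that some edge of $\gamma$ is deep in a relator $\Theta$ of level $k$. Traversed from $y$, the geodesic enters $\Theta$ at depth at most $c_k$, and then the depth increases by one at each step until it exceeds $4c_k$. Consider the $c_k$ edges that it traverses between the depths $3c_k$ and $4c_k$. They are shallow in $\Theta$, and each of them is preceded by at least $2c_k$ edges in $\Theta$. By (\ref{eq:depth}) and (R1) they are not deep in another relator, so they are free.

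Thus $c_k\le n$, and $\Theta$ contains a free edge of $\gamma$. Only finitely many $k$ satisfy $c_k\le n$. If $D$ is the largest diameter of the corresponding graphs $\Theta_k$ (or $0$ if there are none), then $\gamma$ has length at most $n(2D+1)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

\begin{proof} [Theorem~\ref{thm:main}]
The graphs $\Theta_k$ form an expander with girth tending to infinity, and they embed isometrically in $Y$ by Lemma~\ref{lem:gate}~(a).

Let $W$ be the completion of the space of finitely supported functions on $E(Y)$ under the norm $\|z\|:=\sup_o\|z\|_o$. The construction commutes with translations, so $\Gamma$ acts on $W$ by linear isometries. Each $\|\cdot\|_o$ satisfies (\ref{eq:J}) with the constant of Theorem~\ref{thm:local}~(a). By Lemma~\ref{lem:root} and (\ref{eq:eta}), we get $J(W)\le2+\eta$.

Let $X:=W^*$, with the dual representation $\pi$. The number $J(W)^{1/2}$ is the norm of the operator $(x,y)\mapsto(x+y,x-y)$ on $W\oplus_2W$, and the adjoint is given by the same formula. Hence $J(X)=J(W)$.

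For vertices $x,y$ define $b(x,y)\in X$ by
$$b(x,y)(z):=\int_\gamma\theta_z ,$$
where $\gamma$ is any path from $x$ to $y$. This is well defined by (\ref{eq:closed}), and $\|b(x,y)\|\le4d(x,y)$ by Lemma~\ref{lem:root}. We have $b(x,y)+b(y,w)=b(x,w)$ and $b(gx,gy)=\pi(g)b(x,y)$. Therefore
$$g\cdot\xi:=\pi(g)\xi+b(1,g)$$
is an action of $\Gamma$ on $X$ by affine isometries.

Let $\gamma$ be a geodesic from $x$ to $y$, and let $z$ be the indicator function of the set of its $n$ edges that are free for $y$. Lemma~\ref{lem:proper}~(a) gives $b(x,y)(z)=n$, while (\ref{eq:free}) and Lemma~\ref{lem:root} give $\|z\|\le2\sqrt n$. So $\|b(x,y)\|\ge\sqrt n/2$. By Lemma~\ref{lem:proper}~(b), this tends to infinity with $d(x,y)$, and the action is proper.
\end{proof}

\begin{proof} [Corollary~\ref{cor:main}]
Take $\eta=1$. Then $X$ is uniformly non-square, and hence superreflexive \cite{James,Enflo}. By \cite[Proposition~2.3]{BFGM}, it has an equivalent $\pi$-invariant norm that is uniformly convex and uniformly smooth. The action is isometric and proper for this norm too.

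Part (a) holds because an expander does not embed coarsely into $L_p$ \cite{Matousek,Gromov}. For (b), the Baum--Connes conjecture with coefficients fails for every finitely generated group into which an expander with girth tending to infinity embeds coarsely \cite{HLS,WY}.
\end{proof}

\section{Comparison with the Hypergraph Norms}\label{sec:hyper}

\subsection{The Hanner inequality}

Let $E\subseteq V_1\times\ldots\times V_k$ be a finite $k$-partite hypergraph with $m$ edges, and let $s\ge1$. In the terminology of \cite{Hatami}, a semi-norming hypergraph pair $H$ \emph{of Type I with parameter $s$} consists of such data for which
$$\|f\|_H:=\Bigl(\int\prod_{\omega\in E}|f(x_\omega)|^s\Bigr)^{1/|H|},\qquad|H|:=sm,$$
is a semi-norm on complex functions of $k$ variables over every measure space. Here there is one variable for each vertex, and $x_\omega$ is the $k$-tuple of the variables in $\omega$. The following theorem is proved in \cite[Theorem~3.14]{Hatami} for even integers $s$, and is conjectured there for all $s\ge2$.

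\begin{theorem}\label{thm:Hanner}
Let $H$ be semi-norming of Type I with parameter $s\ge2$, and let $q=|H|$. Then for all $f,g$ of finite norm,
$$\|f+g\|_H^q+\|f-g\|_H^q\le(\|f\|_H+\|g\|_H)^q+\bigl|\|f\|_H-\|g\|_H\bigr|^q .$$
\end{theorem}
\begin{proof}
For $u,v\ge0$ put
$$\Psi_\pm(u,v):=\tfrac12\left((u^{1/s}+v^{1/s})^s\pm|u^{1/s}-v^{1/s}|^s\right).$$
These functions are nonnegative and homogeneous of degree $1$. They are also concave, since $\phi(t):=\Psi_\pm(1,t^s)$ satisfies
$$(s-1)\phi'(t)-t\phi''(t)=\tfrac12s(s-1)\left((1+t)^{s-2}\mp|1-t|^{s-2}\right)\ge0 .$$
We may assume that $u_0:=\|f\|_H^s$ and $v_0:=\|g\|_H^s$ are positive. Let $\ell_\pm\ge\Psi_\pm$ be the linear functions tangent to $\Psi_\pm$ at $(u_0,v_0)$. Their coefficients are nonnegative.

Let $F_\pm:=\frac12(|f+g|^s\pm|f-g|^s)$. Since $s\ge2$, for fixed $|f|$ and $|g|$ both $|F_+|$ and $|F_-|$ are nondecreasing in $|{\rm Re}\,f\bar g|$. So pointwise $|F_\pm|\le\Psi_\pm(|f|^s,|g|^s)\le\ell_\pm(|f|^s,|g|^s)$. Now
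$$\|f+g\|_H^q+\|f-g\|_H^q=2\sum_{I\subseteq E,\ |I|\ {\rm even}}\int\prod_{\omega\in I}F_-(x_\omega)\prod_{\omega\notin I}F_+(x_\omega).$$
Bound each factor by $\ell_\pm(|f|^s,|g|^s)$ and expand. To each resulting term apply the H\"older type inequality $\int\prod_\omega|f_\omega(x_\omega)|^s\le\prod_\omega\|f_\omega\|_H^s$ of \cite[Lemma~2.10]{Hatami}. With $\Psi_\pm$ evaluated at $(u_0,v_0)$, this gives the upper bound
$$2\sum_{|I|\ {\rm even}}\Psi_-^{|I|}\Psi_+^{m-|I|}=(\Psi_++\Psi_-)^m+(\Psi_+-\Psi_-)^m ,$$
which is the required one.
\end{proof}

\subsection{Expanders and Gowers norms}

The sequence space defined by a hypergraph pair of Type I has an unconditional basis and finite cotype \cite{Hatami}. So by a theorem of Ozawa \cite{Ozawa}, no expander embeds coarsely into it. The Gowers norms need a different argument. For a finitely supported $y:\mathbb N^k\to\mathbb C$, they are given by
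$$\|y\|_{U_k}^{2^k}:=\sum_{x^0,x^1\in\mathbb N^k}y^{U_k}(x^0,x^1),\qquad y^{U_k}(x^0,x^1):=\prod_{\omega\in\{0,1\}^k}{\cal C}^{|\omega|}y(x_1^{\omega_1},\ldots,x_k^{\omega_k}),$$
where ${\cal C}$ is complex conjugation.

\begin{theorem}\label{thm:Gowers}
For every $k\ge2$, no expander embeds coarsely into the completion of the finitely supported functions under $\|\cdot\|_{U_k}$. In particular the groups of Theorem~\ref{thm:main} do not embed coarsely into this space.
\end{theorem}
\begin{proof}
Let $X_k$ be the space of finitely supported countable families $y=(y_i)$ of such functions, with the semi-norm $\|y\|^{2^k}=\sum_i\|y_i\|_{U_k}^{2^k}$. Fix an expander. We show by induction on $k\ge1$ that every $1$-Lipschitz map $f$ of mean zero from one of its graphs to $X_k$ satisfies $\E\|f\|^{2^k}\le C_k$, where $C_k$ does not depend on the graph. This suffices, because in a large graph of bounded degree most pairs of vertices are far apart.

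For $k=1$ the semi-norm is Hilbertian, and the claim is (\ref{eq:poincare}). Let $k\ge2$ and $q=2^{k-1}$. Define $\Phi:X_k\to\ell_2$ by
$$\Phi(y)(i,x^0,x^1):=\sum_t\,y_i(\cdot,t)^{U_{k-1}}(x^0,x^1).$$
Then $|\Phi(y)|_2=\|y\|^q$. By telescoping and the Gowers--Cauchy--Schwarz inequality (see \cite{Hatami}),
$$|\Phi(y)-\Phi(w)|_2\le q\|y-w\|\max(\|y\|,\|w\|)^{q-1}.$$
So (\ref{eq:poincare}), applied to $\Phi\circ f$, gives
\begin{equation}\label{eq:gowers}
\E\|f\|^{2q}\le\E_{u,v}\ip{\Phi(f(u))}{\Phi(f(v))}+Cq^2\,\E(\|f\|+1)^{2q-2},
\end{equation}
where $u$ and $v$ are independent. On the other hand,
$$\ip{\Phi(y)}{\Phi(w)}=\sum_{i,t,t'}\bigl\|y_i(\cdot,t)\overline{w_i(\cdot,t')}\bigr\|_{U_{k-1}}^q=\|L_wy\|^q ,$$
where $L_w:X_k\to X_{k-1}$ is linear. By the Cauchy--Schwarz inequality $\|L_w\|\le\|w\|$. By the induction hypothesis, the first term on the right of (\ref{eq:gowers}) is therefore at most $C_{k-1}\E\|f\|^q$. Both $q$ and $2q-2$ are smaller than $2q$, so $\E\|f\|^{2q}$ is bounded.
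\end{proof}

\end{document}
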